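\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\title[A golden ratio bound for Fano indices]
{A golden ratio bound for Fano indices of terminal Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\qQ}{\mathrm{q}_{\mathbb Q}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

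\begin{document}

\begin{abstract}
We prove that a terminal weak Fano variety of dimension $n$ and Gorenstein index $r$ has $\mathbb Q$-Fano index at most $(10^{11}r)^{\varphi^{n+1}}$, where $\varphi$ is the golden ratio. A similar bound holds for the anticanonical degree when the variety is $\mathbb Q$-factorial of Picard number $1$. So the growth rate of Sylvester's sequence, which occurs both for Gorenstein canonical and for terminal Fano varieties, cannot occur for Gorenstein terminal ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$, and our terminology follows \cite{KM}.

A \emph{weak Fano} variety is a normal projective variety $X$ with $-K_X$ nef and big; it is \emph{Fano} when $-K_X$ is ample. If $X$ has canonical singularities, its \emph{$\mathbb Q$-Fano index} $\qQ(X)$ is the largest integer $q$ such that $-K_X\sim_{\mathbb Q}qA$ for a Weil divisor $A$. A smooth Fano $n$-fold has index at most $n+1$. In dimension $3$, the optimal bound is $19$ in the terminal case \cite{Suz,Pro}. For canonical threefolds, Jiang and Liu obtained the bound $61$ when the singularities are isolated and $\mathbb Q$-factorial \cite{JL1}, and then the optimal bound $66$ in general \cite{JL2}. In each dimension the index is bounded by Birkar's theorem \cite{Bir}, which does not say how the bound grows.

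\begin{ques}[cf.\ \cite{Wang}]\label{ques}
How fast does the largest $\mathbb Q$-Fano index grow with the dimension, and how does the growth depend on the class of singularities?
\end{ques}

The standard examples come from Sylvester's sequence, given by $s_0=2$ and $s_{k+1}=s_k(s_k-1)+1$. It satisfies $s_k-1\geq 2^{2^{k-1}}$ for $k\geq 1$.

\begin{ex}\label{ex.known}
\begin{enumerate}
\item There is a Gorenstein canonical weighted projective space of dimension $n$ and index $s_n-1$ \cite{Nill}.
\item For $n\geq 3$ there is a terminal weighted projective space of dimension $n$ and index $\frac12(s_{n-1}-1)^2-1$ \cite{Wang}.
\item For $n=2k+1\geq 5$ there is a Gorenstein terminal weighted projective space of dimension $n$, index $2(s_k-1)$ and degree $2^{k+1}(s_k-1)^4$ \cite{Wang}. This series extends examples of Kasprzyk \cite{Kas}.
\end{enumerate}
\end{ex}

The logarithm of the index has order $2^n$ in (1) and (2), but only order $(\sqrt2)^n$ in (3). We show that a drop in the base is forced for all Gorenstein terminal Fano varieties, and more generally for terminal ones of bounded Gorenstein index $r_X$. No assumption on the Picard number or on $\mathbb Q$-factoriality is needed. Put $\varphi=\frac{1+\sqrt5}{2}$.

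\begin{thm}\label{thm.main}
Let $X$ be a terminal weak Fano variety of dimension $n$. Then
\[
\qQ(X)\leq (10^{11}r_X)^{\varphi^{n+1}}.
\]
\end{thm}

In particular, a terminal weak Fano $n$-fold with $\qQ(X)\geq 2^{2^{n-1}}$, as in Example~\ref{ex.known}(2), has doubly exponential Gorenstein index: it satisfies $\log_2(10^{11}r_X)\geq \frac14(2/\varphi)^n$. The same proof bounds the degree when the Picard number is $1$.

\begin{thm}\label{thm.degree}
Let $X$ be a $\mathbb Q$-factorial terminal Fano variety of dimension $n$ and Picard number $1$. Then
\[
(-K_X)^n\leq (10^{11}r_X)^{\varphi^{n+2}}.
\]
\end{thm}

Theorem~\ref{thm.degree} does not extend to all terminal weak Fano varieties. Indeed, the varieties in Example~\ref{ex.known}(1) have degree $s_n-1$, and so do their terminalizations. For quotient singularities we also show that the base tends to $1$ as the discrepancies grow.

\begin{thm}\label{thm.quotient}
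For each integer $m\geq1$ there is a constant $C_m$ with the following property. Let $X$ be a weak Fano $n$-fold with quotient singularities such that every divisor over $X$ with center in $\Sing(X)$ has discrepancy at least $m$. Then
\[
\log \qQ(X)\leq C_m\,(m+1)^{n/m}\log(2r_X).
\]
The base $(m+1)^{1/m}$ cannot be replaced by a number smaller than $2^{1/(m+1)}$, even for $r_X=1$.
\end{thm}

These results answer Question~\ref{ques} only in part. For Gorenstein terminal varieties they place the optimal base between $\sqrt2$ and $\varphi$, and we do not determine it. The constant $10^{11}$ has not been optimized: for $r_X=1$, the bound in Theorem~\ref{thm.main} is smaller than $s_n-1$ once $n\geq 22$.

The proof studies the foliations in a Harder--Narasimhan filtration of $\cT_X$. Their slopes bound the degrees of their leaves from above (\S\,\ref{sec.degree}). In turn, the degree of a leaf bounds the remaining slopes from below. Alternating these two estimates gives a recursion of Sylvester type. The main point is that, on a terminal variety, the second estimate remains true with the leaf replaced by a \emph{divisor} in the leaf (\S\,\ref{sec.codim2}). This delays the recursion by one step and makes it of Fibonacci type. To treat arbitrary Picard number, we choose the polarization by solving an extremal problem on the movable cone (\S\,\ref{sec.class}).

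The closest earlier work is \cite{JL1} and the paper \cite{BY} of Bie and Yu, which gives sharp degree bounds for $\mathbb Q$-factorial Gorenstein Fano fourfolds of Picard number $1$ with canonical or terminal singularities. Both papers compare the boundary of a general leaf with the discrepancies of $X$, and both pass to the minimal resolution of a two-dimensional leaf. We apply this idea at the codimension $2$ points of a leaf of any dimension. Lemma~\ref{lem.jets} is a version along leaves of the jet estimate in \cite[\S\,3]{BY}, where the underlying filtration is attributed to Lyu and Zhang. Counting jets along leaves goes back to Bost \cite{Bost} and Bogomolov--McQuillan \cite{BM}.

\section{Preliminaries}

\subsection{Gorenstein index and Fano index}\label{sub.index}

We write $r_X$ for the least positive integer $r$ such that $rK_X$ is Cartier. If $X$ is terminal, then every exceptional divisor over $X$ has discrepancy at least $1/r_X$.

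A terminal weak Fano variety $X$ has a small projective $\mathbb Q$-factorialization $X'$ by \cite[Corollary~1.4.3]{BCHM}. It is again a terminal weak Fano variety, $r_{X'}$ divides $r_X$, and $\qQ(X')\geq\qQ(X)$. So it suffices to prove our theorems for $\mathbb Q$-factorial varieties.

Let $X$ be $\mathbb Q$-factorial. We call $\gamma\in N_1(X)_{\mathbb R}$ \emph{Weil integral} if $D\cdot\gamma\in\mathbb Z$ for every Weil divisor $D$. From the definition of the index we get
\begin{equation}\label{eq.index}
\qQ(X)\leq -K_X\cdot\gamma\qquad\text{if $\gamma$ is Weil integral and $-K_X\cdot\gamma>0$.}
\end{equation}

\subsection{Slopes}\label{sub.slopes}

Let $X$ be a normal $\mathbb Q$-factorial projective variety. The cone $\Mov(X)\subset N_1(X)_{\mathbb R}$ of \emph{movable} classes is the dual of the pseudo-effective cone. A subvariety $Y$ through a very general point belongs to a covering family. Hence $H^{\dim Y-1}\cdot Y$ is movable for every nef divisor $H$.

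For $0\neq\alpha\in\Mov(X)$, the slope of a torsion-free sheaf is its degree $c_1\cdot\alpha$ divided by its rank. Harder--Narasimhan filtrations exist, and reflexive tensor products of semistable sheaves are semistable \cite[Corollary~2.26, Theorem~4.2]{GKP}.

If $\pi\colon W\to X$ is a resolution, we define $\alpha_W\in\Mov(W)$ by $D\cdot\alpha_W=\pi_*D\cdot\alpha$. Exceptional divisors have degree $0$ on $\alpha_W$. Therefore torsion-free sheaves on $X$ and on $W$ that agree away from $\Exc(\pi)$ have the same Harder--Narasimhan slopes.

\begin{lem}\label{lem.nef}
Let $X$ be a $\mathbb Q$-factorial klt weak Fano $n$-fold and $\mathcal Q\neq0$ a torsion-free quotient of $\cT_X$. Then $c_1(\mathcal Q)$ is pseudo-effective, and $c_1(\mathcal Q)\cdot B^{n-1}\geq1$ for every very ample divisor $B$.
\end{lem}

\begin{proof}
The first assertion is \cite[Theorem~1.4]{Ou}. The number $c_1(\mathcal Q)\cdot B^{n-1}$ is thus a non-negative integer. If it vanishes, then $c_1(\mathcal Q)\equiv0$, so $c_1(\mathcal Q)$ is torsion by the basepoint-free theorem. The associated cyclic quasi-\'etale cover then carries a non-zero reflexive form of positive degree. This cover is a klt weak Fano variety, hence rationally connected \cite{Zhang}, and we contradict \cite[Theorem~5.1]{GKKP}.
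\end{proof}

\subsection{Foliations}\label{sub.fol}

For a foliation $\cF$ we put $K_\cF=-c_1(\cF)$. We use three known facts.

\begin{enumerate}
\item[(F1)] Let $X$ be normal, $\mathbb Q$-factorial and projective. If a term of the Harder--Narasimhan filtration of $\cT_X$ with respect to a movable class has positive minimal slope, then it is an algebraically integrable foliation. See \cite[Theorem~1.1]{CP} and \cite[Proposition~2.2]{Ou}.

\item[(F2)] Let $\cF$ be an algebraically integrable foliation on such an $X$, and let $e\colon U\to X$ be its normalized family of leaves, with induced foliation $\cF_U$. Then the $e$-exceptional $\mathbb Q$-divisor $\Delta_U$ defined by $e^*K_\cF=K_{\cF_U}+\Delta_U$ is effective. See \cite[\S\,3.6]{Dru21} or \cite[\S\,5]{JL1}.

\item[(F3)] Let $g\colon T\to Z$ be a fibration of smooth projective varieties, $\mathcal G$ the foliation it induces, and $B$ an effective $\mathbb Q$-divisor with $(T,B)$ klt. If $K_T+B$ is pseudo-effective on a very general fiber, then $K_{\mathcal G}+B$ is pseudo-effective. This is \cite[Theorem~3.4]{CP}, applied on a suitable birational model of $g$ and pushed forward to $T$; see also \cite[\S\,4]{Dru17}.
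\end{enumerate}

\section{Choosing the movable class}\label{sec.class}

From now on, $X$ is a $\mathbb Q$-factorial terminal weak Fano $n$-fold. We set
\[
r=r_X,\qquad H=-rK_X.
\]
Let $\alpha\in\Mov(X)$ satisfy $H\cdot\alpha=1$. Let $\beta_1\geq\dots\geq\beta_n$ be the Harder--Narasimhan slopes of $\cT_X$, repeated according to rank, and put
\[
\sigma_k=\beta_{k+1}+\dots+\beta_n,\qquad\text{so that } \sigma_0=1/r.
\]
We call $k\in\{1,\dots,n\}$ a \emph{break} if $k=n$ or $\beta_k>\beta_{k+1}$. For a break $k$, let $\cF_k$ be the term of rank $k$ in the filtration and let $N_k=c_1(\cT_X/\cF_k)$. Then $N_k\cdot\alpha=\sigma_k$.

If the Picard number is $1$, then $N_k\equiv\sigma_kH$. The next proposition replaces this relation in general.

\begin{prop}\label{prop.class}
The class $\alpha$ can be chosen so that $\beta_n>0$ and
\[
N_k\cdot\gamma\leq 2^k\sigma_k\,H\cdot\gamma
\]
for every break $k$ and every $\gamma\in\Mov(X)$.
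\end{prop}

\begin{proof}
For $1\leq k<n$ and $\xi\in\Mov(X)$, let $\tau_k(\xi)$ be the infimum of $c_1(\mathcal Q)\cdot\xi$ over all torsion-free quotients $\mathcal Q$ of $\cT_X$ of rank $n-k$. As an infimum of linear functions, $\tau_k$ is homogeneous, superadditive and upper semicontinuous. By Lemma~\ref{lem.nef} it is non-negative, and it is positive at $B^{n-1}$ for $B$ very ample. Since $H$ is big, the set $\{\xi\in\Mov(X)\mid H\cdot\xi=1\}$ is compact. Choose a point $\alpha$ of this set at which
\[
\Phi(\xi)=\prod_{k=1}^{n-1}\tau_k(\xi)^{2^{-k}}
\]
is maximal. Then all $\tau_k(\alpha)$ are positive. As $-K_X\cdot\alpha>0$ too, we get $\beta_n>0$.

Let $k<n$ be a break, and let $\mathcal E\neq\cF_k$ be a saturated subsheaf of $\cT_X$ of rank $k$. Its image in $\cT_X/\cF_k$ has some rank $t\geq1$ and degree at most $t\beta_{k+1}$. The sheaf $\mathcal E\cap\cF_k$ has degree at most $c_1(\cF_k)\cdot\alpha-t\beta_k$. Hence
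\[
c_1(\cT_X/\mathcal E)\cdot\alpha\geq\sigma_k+(\beta_k-\beta_{k+1}).
\]
Moreover $c_1(\cT_X/\mathcal E)\cdot\gamma\geq0$. So for small $\varepsilon>0$,
\[
\tau_k(\alpha+\varepsilon\gamma)=\sigma_k+\varepsilon N_k\cdot\gamma,\qquad \tau_k(\alpha)=\sigma_k.
\]
For the other indices, $\tau_i(\alpha+\varepsilon\gamma)\geq\tau_i(\alpha)$. Since $\Phi$ is homogeneous of degree less than $1$, maximality gives
\[
\Bigl(1+\varepsilon\frac{N_k\cdot\gamma}{\sigma_k}\Bigr)^{2^{-k}}
\leq\frac{\Phi(\alpha+\varepsilon\gamma)}{\Phi(\alpha)}\leq1+\varepsilon H\cdot\gamma.
\]
Comparing derivatives at $\varepsilon=0$ proves the inequality. For $k=n$ both of its sides vanish.
\end{proof}

We fix such an $\alpha$ and put
\[
P_k=(\beta_1\cdots\beta_k)^{-1}.
\]
Since $0<\beta_i\leq1$, we have $1=P_0\leq P_1\leq\dots\leq P_n$.

\section{Degrees of leaves}\label{sec.degree}

By (F1), each $\cF_k$ is an algebraically integrable foliation. By the basepoint-free theorem, $H$ is the pullback of an ample Cartier divisor $H_0$ under a birational contraction $X\to X_0$.

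For a break $k$, send a general point of $X$ to the closure of its leaf and to the image of this closure in $X_0$. This defines a rational map $X\dashrightarrow\Hilb(X)\times\Hilb(X_0)$. Let $T_k$ be a resolution of the closure of its image. We obtain flat families
\[
\cU_k\subset T_k\times X,\qquad \cU_k^0\subset T_k\times X_0
\]
over $T_k$, whose total spaces are integral and birational to $X$. Note that $T_n$ is a point. After further blow-ups, the maps $T_j\to T_k$ for $j<k$ are morphisms. Fix a log resolution $\pi\colon W\to X$ on which all maps $f_k\colon W\to T_k$ are morphisms. We also write $H$ for $\pi^*H$, and we denote by $\cF_{k,W}$ the foliation induced by $f_k$. Let
\[
d_k=H^k\cdot V,
\]
where $V$ is a general fiber of $f_k$. This is a positive integer.

\begin{lem}\label{lem.jets}
Let $k$ be a break.
\begin{enumerate}
\item We have $d_k\leq(1+\frac1k)^kP_k<3P_k$.
\item There is a nef class $M_k$ on $T_k$ such that $f_k^*M_k\cdot\alpha_W\leq(k+1)d_k$ and
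\[
M_k\cdot\Gamma=H_0^{k+1}\cdot(\cU^0_k\times_{T_k}\Gamma)
\]
for every curve $\Gamma\subset T_k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $m\gg0$, the direct image $\cV_m$ of $\cO_{\cU^0_k}(mH_0)$ on $T_k$ is a locally free quotient of $H^0(X,mH)\otimes\cO_{T_k}$, and the higher direct images vanish. Its rank is
\[
R_m=d_km^k/k!+O(m^{k-1}).
\]

Work on the open subset of $W$ where $\cF_{k,W}$ is a subbundle of $\cT_W$; its complement has codimension at least $2$. Let $\mathcal K_i\subset H^0(X,mH)\otimes\cO_W$ be the kernel of the evaluation of jets of order less than $i$ along the leaves. The derivatives of order $i$ give injections
\[
\mathcal K_i/\mathcal K_{i+1}\hookrightarrow\Sym^i(\cF_{k,W}^*)\otimes\cO_W(mH).
\]
The $\mathcal K_i$ are saturated, so they stabilize. At a general point, the stable term consists of the sections vanishing on the leaf through that point. So the sheaves $\mathcal K_i/\mathcal K_{i+1}$ are the graded pieces of a filtration of $f_k^*\cV_m$.

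By \S\,\ref{sub.slopes}, the Harder--Narasimhan slopes of $\Sym^i(\cF_{k,W}^*)\otimes\cO_W(mH)$ are the numbers $m-\sum_ja_j\beta_j$, where $a\in\mathbb Z_{\geq0}^k$ and $\sum_j a_j=i$. Let $J(R)$ be the sum of the $R$ smallest values of $\sum_ja_j\beta_j$ on $\mathbb Z^k_{\geq0}$, counted with multiplicity. The degree of a subsheaf of rank $b$ is at most the sum of the $b$ largest slopes, and $\cV_m$ is globally generated. Therefore
\begin{equation}\label{eq.jets}
0\leq f_k^*c_1(\cV_m)\cdot\alpha_W\leq mR_m-J(R_m).
\end{equation}
The simplex $\{a\in\mathbb R^k_{\geq0}\mid\sum_j a_j\beta_j\leq x\}$ has volume $P_kx^k/k!$, and the mean of $\sum_j a_j\beta_j$ on it is $\frac{k}{k+1}x$. Thus
\[
\frac{J(R)}{R}\sim\frac{k}{k+1}\Bigl(\frac{k!\,R}{P_k}\Bigr)^{1/k}\qquad(R\to\infty).
\]
Dividing \eqref{eq.jets} by $mR_m$ and letting $m\to\infty$ gives (1).

If $\Gamma'$ is the normalization of a curve $\Gamma\subset T_k$, then
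\[
c_1(\cV_m)\cdot\Gamma=\chi(\cU^0_k\times_{T_k}\Gamma',mH_0)-R_m\,\chi(\cO_{\Gamma'}).
\]
So $M_k=\lim_{m\to\infty}(k+1)!\,c_1(\cV_m)/m^{k+1}$ exists in $N^1(T_k)_{\mathbb R}$ and has the stated degrees on curves. In particular it is nef. The bound on $f_k^*M_k\cdot\alpha_W$ follows from \eqref{eq.jets} and $J\geq0$.
\end{proof}

We will need divisors of small degree in the leaves.

\begin{lem}\label{lem.divisor}
Let $j<k$ be breaks with $k-j\leq2$. Then a very general point of $W$ lies on a subvariety $Y$ of dimension $k-1$ that is contained in a fiber of $f_k$ and satisfies
\[
H^{k-1}\cdot Y\leq12kP_{k-1}.
\]
\end{lem}

\begin{proof}
If $j=k-1$, take a fiber of $f_j$ and use Lemma~\ref{lem.jets}(1).

Suppose $j=k-2$. Let $\mathcal G$ be the foliation of rank $2$ on $T_j$ induced by $T_j\to T_k$. It is a subbundle on an open set $T^\circ$ whose complement has codimension at least $2$. Over $T^\circ$, the differential of $f_j$ gives an injection $\cF_{k,W}/\cF_{j,W}\to f_j^*\mathcal G$. Since $\cU_j\to T_j$ is flat, every divisor on $W$ lying over $T_j\setminus T^\circ$ is $\pi$-exceptional. Hence
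\[
-f_j^*K_{\mathcal G}\cdot\alpha_W\geq\beta_{k-1}+\beta_k.
\]
Put $\lambda=\beta_{k-1}/((k-1)d_j)$. By Lemma~\ref{lem.jets}(2),
\[
f_j^*(K_{\mathcal G}+\lambda M_j)\cdot\alpha_W\leq-\beta_k<0.
\]
So $K_{\mathcal G}+\lambda M_j$ is not pseudo-effective. As $M_j$ is nef, we can choose an effective ample $\mathbb Q$-divisor $B$ such that $B-\lambda M_j$ is ample, $(T_j,B)$ is klt, and $K_{\mathcal G}+B$ is still not pseudo-effective.

Let $t\in T_j$ be very general, and let $S$ be the fiber of $T_j\to T_k$ through $t$. It is a smooth surface, and $K_S+B|_S$ is not pseudo-effective by (F3). So there is a smooth ample curve $C\subset S$ through $t$ with $0<B\cdot C<-K_S\cdot C$. By the Miyaoka--Mori theorem \cite[Theorem~II.5.8]{Kol}, there is a rational curve $\Gamma\subset S$ through $t$ with
\[
\lambda M_j\cdot\Gamma\leq B\cdot\Gamma\leq4\,\frac{B\cdot C}{-K_S\cdot C}<4.
\]
Let $Y$ be the component of $f_j^{-1}(\Gamma)$ containing $f_j^{-1}(t)$. It maps birationally onto $\cU^0_j\times_{T_j}\Gamma$. Therefore
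\[
H^{k-1}\cdot Y=M_j\cdot\Gamma<\frac{4(k-1)d_j}{\beta_{k-1}}<12kP_{k-1}.\qedhere
\]
\end{proof}

\section{Geometry of leaves in codimension two}\label{sec.codim2}

Fix a break $k$ and a general fiber $V$ of $f_k$. Since $X$ is $\mathbb Q$-factorial, $\Exc(\pi)$ is a union of prime divisors $E_i$. Write
\[
K_W=\pi^*K_X+\sum_i a_iE_i,\qquad \pi^*K_{\cF_k}=K_{\cF_{k,W}}+\Delta,
\]
with $\Delta$ exceptional. Because $X$ is terminal, $a_i\geq1/r$ for all $i$. Put
\[
\Theta=\Delta|_V+\sum_i a_iE_i|_V.
\]
This divisor is supported in $V\cap\Exc(\pi)$. Both $K_W$ and $K_{\cF_{k,W}}$ restrict to $K_V$, so
\[
K_V+\Delta|_V\sim_{\mathbb Q}\pi^*K_{\cF_k}|_V,\qquad \Theta\sim_{\mathbb Q}\pi^*N_k|_V.
\]

Let $G$ be the normalization of $\pi(V)$ and $\nu\colon V\to G$ the induced birational morphism. Then $G$ is a general fiber of the family of leaves, and $\nu_*(\Delta|_V)$ is effective by (F2). Hence $\nu_*\Theta\geq0$. As $\Theta$ is $\mathbb Q$-linearly equivalent to a pullback from $G$, we have
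\begin{equation}\label{eq.theta}
\Theta=\nu^*\nu_*\Theta\geq0.
\end{equation}
Below, Weil divisors on $X$ are always moved in their linear equivalence classes so that their supports do not contain $\pi(V)$.

\begin{lem}\label{lem.local}
Let $E\subset V$ be a prime divisor such that $\nu(E)$ has codimension at most $2$ in $G$. Then one of the following holds:
\begin{enumerate}
\item $\mult_E\Theta\geq1/r$;
\item $\mult_E\Theta=0$, and $\mult_E(\pi^*D|_V)\in\mathbb Z$ for every Weil divisor $D$ on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Localize $G$ at the generic point of $\nu(E)$. This gives a normal local scheme of dimension at most $2$. Let $\widetilde G$ be its minimal resolution, which is the scheme itself if it is regular. After localization, $\nu$ factors through a morphism $\psi\colon V\to\widetilde G$.

Put $\widetilde\Delta=\psi_*(\Delta|_V)$. The divisor $K_{\widetilde G}+\widetilde\Delta$ is numerically trivial over $G$, and $K_{\widetilde G}$ is nef over $G$. The pushforward of $\widetilde\Delta$ to $G$ is effective. So $\widetilde\Delta\geq0$ by the negativity lemma.

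Let $\Sigma$ be the pushforward to $\widetilde G$ of the reduced divisor $V\cap\Exc(\pi)$. Then $\psi_*\Theta$ is supported in $\Sigma$. From $\widetilde\Delta\geq0$ and $a_i\geq1/r$ we get
\[
\psi_*\Theta\geq\frac1r\Sigma.
\]
Moreover, $\Theta=\psi^*\psi_*\Theta$ by \eqref{eq.theta}.

If $\psi(E)\subset\Sigma$, then (1) holds, because $\Sigma$ is Cartier on the regular scheme $\widetilde G$. Suppose $\psi(E)\not\subset\Sigma$. Then $\mult_E\Theta=0$. The divisor $\pi^*D|_V$ is a pullback from $G$, so it equals $\psi^*\psi_*(\pi^*D|_V)$. It has integer coefficients outside $\Exc(\pi)$. Thus $\psi_*(\pi^*D|_V)$ has integer coefficients, and hence is Cartier, on $\widetilde G\setminus\Sigma$. This gives (2).
\end{proof}

\begin{prop}\label{prop.gap}
Let $Y\subset V$ be a subvariety of dimension $l\geq\max\{1,k-1\}$ that is not contained in $\Exc(\pi)$. Put $\gamma=\pi_*(H^{l-1}\cdot Y)$. If $N_k\cdot\gamma<1/r$, then $N_k\cdot\gamma=0$ and $\gamma$ is Weil integral.
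\end{prop}

\begin{proof}
For each component $E$ of $V\cap\Exc(\pi)$, put $n_E=E\cdot H^{l-1}\cdot Y$, computed on the smooth variety $V$. This is a non-negative integer. If $n_E>0$, then $\dim\pi(E)\geq l-1\geq k-2$, so Lemma~\ref{lem.local} applies to $E$. For any Weil divisor $D$ on $X$,
\begin{equation}\label{eq.sums}
N_k\cdot\gamma=\sum_En_E\mult_E\Theta,\qquad
D\cdot\gamma\equiv\sum_En_E\mult_E(\pi^*D|_V)\pmod{\mathbb Z}.
\end{equation}
The terms of the first sum are non-negative by \eqref{eq.theta}. If this sum is less than $1/r$, then every $E$ with $n_E>0$ falls under case (2) of Lemma~\ref{lem.local}. Both conclusions follow.
\end{proof}

\begin{rem}
For $l=k-1$ the proposition fails on canonical varieties. On the Gorenstein threefold $\mathbb P(1,1,4,6)$, consider the projection to $\mathbb P(1,1)$. The determinant of the normal sheaf of its foliation has degree $1/3$ on the closure of a general fiber of the projection to $\mathbb P(1,1,4)$.
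\end{rem}

\section{Bounding the Fano index}\label{sec.bound}

We first select a sequence of breaks, which we call \emph{stages}. Start with $j=0$. Given $j<n$, there is an integer $t$ with $1\leq t\leq n-j$ and
\[
\beta_{j+t}\geq\frac{\sigma_j}{2t^2},
\]
because $\sum_{t\geq1}\frac1{2t^2}<1$. Take the largest such $t$. By maximality, $k=j+t$ is a break. We declare it to be the next stage, with \emph{predecessor} $j$, and continue until we reach $n$. Putting $U_k=\log(rP_k)\geq0$, we have $U_0=\log r$ and
\begin{equation}\label{eq.U}
U_k\leq U_j+t\log(1/\sigma_j)+t\log(2t^2).
\end{equation}
We also put $c_k=\log(12k\cdot2^k)$. This is increasing in $k$, and $c_k\leq k+3$.

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.degree}]
By \S\,\ref{sub.index} we may assume that $X$ is $\mathbb Q$-factorial, and we keep the notation above.

\smallskip
\textbf{Step 1.} We attach a curve class to each stage.

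Let $k$ be a stage with predecessor $j$. If $j\geq1$ and $k-j\leq2$, let $Y_k$ be the subvariety given by Lemma~\ref{lem.divisor}. Otherwise let $Y_k$ be a very general fiber of $f_k$. Put
\[
\gamma_k=\pi_*(H^{\dim Y_k-1}\cdot Y_k),\qquad S_k=\log(2^kr\,H\cdot\gamma_k).
\]
The class $\gamma_k$ is movable and $H\cdot\gamma_k$ is a positive integer, so $S_k\geq0$. Lemmas~\ref{lem.jets} and~\ref{lem.divisor} give
\begin{align}
S_k&\leq U_k+c_k &&\text{in all cases},\label{eq.S1}\\
S_k&\leq U_{k-1}+c_k &&\text{if $j\geq1$ and $k-j\leq2$}.\label{eq.S2}
\end{align}

Let $p$ be the first stage with $N_p\cdot\gamma_p<1/r$. It exists because $N_n=0$. By Proposition~\ref{prop.gap}, $N_p\cdot\gamma_p=0$ and $\gamma_p$ is Weil integral. So \eqref{eq.index} gives
\begin{equation}\label{eq.q}
\log\qQ(X)\leq S_p.
\end{equation}
For a stage $j<p$, Proposition~\ref{prop.class} gives $1/r\leq 2^j\sigma_jH\cdot\gamma_j$, that is,
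\begin{equation}\label{eq.sigma}
\log(1/\sigma_j)\leq S_j.
\end{equation}

\smallskip
\textbf{Step 2.} Put
\[
\Psi_k=U_k+\varphi^{-1}S_k,\qquad \varepsilon_k=\varphi k\log(2k^2)+3c_k.
\]
We claim that a stage $k\leq p$ with predecessor $j\geq1$ satisfies
\begin{equation}\label{eq.Psi}
\Psi_k\leq\varphi^{k-j}\Psi_j+\varepsilon_k.
\end{equation}
Write $t=k-j$ and $b=\log(2t^2)$. By \eqref{eq.U} and \eqref{eq.sigma}, $U_k\leq U_j+tS_j+tb$. We use repeatedly that $1+\varphi^{-1}=\varphi$.

If $t=1$, then $S_k\leq U_j+c_k$ by \eqref{eq.S2}. Hence
\[
\Psi_k\leq\varphi U_j+S_j+b+\varphi^{-1}c_k=\varphi\Psi_j+b+\varphi^{-1}c_k.
\]

If $t=2$, then $\beta_{k-1}\geq\beta_k\geq\sigma_j/8$, so \eqref{eq.S2} gives $S_k\leq U_j+S_j+b+c_k$. Since $2+\varphi^{-1}=\varphi^2$, we get
\begin{align*}
\Psi_k&\leq\varphi U_j+\varphi^2S_j+\varphi^2b+\varphi^{-1}c_k\\
&=\varphi^2\Psi_j+(S_j-U_j)+\varphi^2b+\varphi^{-1}c_k.
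\end{align*}
Here $S_j-U_j\leq c_j$ by \eqref{eq.S1}.

If $t\geq3$, then \eqref{eq.S1} gives
\[
\Psi_k\leq\varphi U_k+\varphi^{-1}c_k\leq\varphi U_j+\varphi tS_j+\varphi tb+\varphi^{-1}c_k.
\]
For integers $t\geq3$ we have $\varphi t-\varphi^{t-1}\leq\sqrt5\leq\varphi^t-\varphi$. Together with $0\leq S_j\leq U_j+c_j$, this yields
\[
\varphi U_j+\varphi tS_j\leq\varphi^tU_j+\varphi^{t-1}S_j+\sqrt5\,c_j=\varphi^t\Psi_j+\sqrt5\,c_j.
\]

In each case $\Psi_k-\varphi^t\Psi_j\leq\varphi tb+(\sqrt5+\varphi^{-1})c_k\leq\varepsilon_k$. This proves \eqref{eq.Psi}.

\smallskip
\textbf{Step 3.} We add up these inequalities.

For the first stage $k$, inequality \eqref{eq.U} with $\sigma_0=1/r$ gives $U_k\leq(k+1)\log r+k\log(2k^2)$. By \eqref{eq.S1} and $k+1\leq\varphi^{k+1}$, we obtain $\Psi_k\leq\varphi^{k+2}\log r+\varepsilon_k$. Iterating \eqref{eq.Psi} now gives
\[
\varphi^{-p}\Psi_p\leq\varphi^2\log r+\sum_{k\geq1}\varphi^{-k}\varepsilon_k.
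\]
From $\log(2k^2)\leq k+\frac12$ and $c_k\leq k+3$ we get $\varepsilon_k\leq\varphi k^2+4k+9$. The sums of $\varphi^{-k}$, $k\varphi^{-k}$ and $k^2\varphi^{-k}$ over $k\geq1$ are $\varphi$, $\varphi^3$ and $\varphi^6$. So the series is at most $\varphi^7+4\varphi^3+9\varphi<61$. Since $c_p\leq3\varphi^p$ and $64<\varphi^2\log10^{11}$, it follows that
\begin{equation}\label{eq.final}
\Psi_p+c_p\leq\varphi^{p+2}\log(10^{11}r).
\end{equation}

By \eqref{eq.S1}, $\varphi S_p=S_p+\varphi^{-1}S_p\leq\Psi_p+c_p$. Theorem~\ref{thm.main} follows from \eqref{eq.q}, \eqref{eq.final} and $p\leq n$.

Finally, suppose that $X$ has Picard number $1$. Then $N_k\equiv\sigma_kH$ is ample for every break $k<n$, so $N_p\cdot\gamma_p=0$ forces $p=n$. By Lemma~\ref{lem.jets}(1),
\[
\log\bigl((-K_X)^n\bigr)\leq\log d_n\leq U_n+\log3\leq\Psi_n+c_n.
\]
Theorem~\ref{thm.degree} follows from \eqref{eq.final}.
\end{proof}

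\section{Quotient singularities with large discrepancies}

Let $X$ be as in Theorem~\ref{thm.quotient}. It is $\mathbb Q$-factorial and terminal, so the previous sections apply. We keep the notation of \S\,\ref{sec.codim2}.

\begin{prop}\label{prop.gapquot}
Let $Y\subset V$ be a subvariety of dimension $l\geq\max\{1,k-m+1\}$ that is not contained in $\Exc(\pi)$. Put $\gamma=\pi_*(H^{l-1}\cdot Y)$. If $N_k\cdot\gamma<1$, then $\gamma$ is Weil integral.
\end{prop}

\begin{proof}
Formulas \eqref{eq.sums} still hold, and $n_E>0$ implies $\dim\pi(E)\geq k-m$. Fix such a component $E$, and suppose that $\mult_E(\pi^*D|_V)\notin\mathbb Z$ for some Weil divisor $D$. It suffices to show that $\mult_E\Theta\geq1$.

At a general point $w\in E$, choose analytic coordinates $(x,y,z)$ on $W$ such that $\Exc(\pi)=\{x=0\}$ and $f_k=z=(z_1,\dots,z_{n-k})$. Near $\pi(w)$, write $X$ as the quotient of a ball $\Omega\subset\mathbb C^n$ by a finite linear group without reflections. Let $g$ be the monodromy of this cover around $\{x=0\}$, and let $a$ be its order. After the substitution $x=u^a$, the map $\pi$ lifts to a holomorphic map $\Pi(u,y,z)$ to $\Omega$ with
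\[
\Pi(e^{2\pi i/a}u,y,z)=g\,\Pi(u,y,z).
\]
As $D$ becomes Cartier on $\Omega$, our assumption implies $g\neq1$. Write the eigenvalues of $g$ as $e^{2\pi i\theta_s}$ with $0\leq\theta_s<1$. The weights $\theta_s$ define an integer-valued divisorial valuation on $X$, with center in $\Sing(X)$ and log discrepancy $\sum_s\theta_s$. Hence $\sum_s\theta_s\geq m+1$.

On the disc $\{y=z=0\}$, let $\mathbb F$ be the subbundle of $\Pi^*\cT_\Omega$ generically spanned by $\partial_u\Pi$ and the $\partial_{y_s}\Pi$. It is equivariant. Its fiber at $u=0$ contains the vectors $\partial_{y_s}\Pi(0)$, which span a $g$-fixed subspace of dimension at least $k-m$. So at most $m$ of the weights on this fiber are non-zero. It follows that the weights on the fiber of $\Pi^*\cT_\Omega/\mathbb F$ have sum at least $1$.

Choose a frame of this quotient bundle consisting of eigenvectors. The component of weight $\theta$ of an equivariant section is divisible by $u^{a\theta}$. The sections $\partial_{z_s}\Pi$ are equivariant, so their wedge product in $\det(\Pi^*\cT_\Omega/\mathbb F)$ is divisible by $u^a$.

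Let $\omega$ be a holomorphic $(n-k)$-form on $\Omega$, without zeros in codimension $1$, that defines the pullback of $\cF_k$. Then $\Pi^*\omega=h\,dz_1\wedge\dots\wedge dz_{n-k}$. The divisor of $h$ is the pullback of
\[
\pi^*(K_{\cF_k}-K_X)-(K_{\cF_{k,W}}-K_W)=\Delta+\sum_i a_iE_i.
\]
So $h$ vanishes to order $a\mult_E\Theta$ on the disc. Since $\omega$ annihilates $\mathbb F$, the previous paragraph shows that this order is at least $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.quotient}]
We use the stages of \S\,\ref{sec.bound}. For a stage $k$, let $k'$ be the smallest stage with $k'\geq k-m+1$; thus $1\leq k'\leq k$. Let $\gamma_k=\pi_*(H^{k'-1}\cdot Y_k)$, where $Y_k$ is a very general fiber of $f_{k'}$. Then $0<H\cdot\gamma_k<3P_{k'}$.

Let $p$ be the first stage with $N_p\cdot\gamma_p<1$. By Proposition~\ref{prop.gapquot} and \eqref{eq.index},
\[
\log\qQ(X)\leq U_p+\log3.
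\]
For stages $k<p$, Proposition~\ref{prop.class} gives $\log(1/\sigma_k)\leq U_{k'}+c_k$.

Given a stage $j<p$, let $j^+$ be the first stage that is at least $\min\{j+m,p\}$. Every stage $k$ with $j\leq k<j^+$ has $k'\leq j$, and so $\log(1/\sigma_k)\leq U_j+c_k$. Adding the inequalities \eqref{eq.U} between $j$ and $j^+$ gives
\[
U_{j^+}\leq(1+j^+-j)\,U_j+O\bigl((j^+)^2\bigr),
\]
with an absolute implied constant. Put $\lambda=(m+1)^{1/m}>1$, so that $1+t\leq\lambda^t$ for $t\geq m$. Start at the first stage $k$, where $U_k\leq(k+1)\log r+O(k^2)$, and iterate $j\mapsto j^+$ until $p$ is reached. Every step except possibly the last has $j^+-j\geq m$. A shorter last step contributes a factor at most $m$. Since $\sum_k k^2\lambda^{-k}$ converges, we obtain $U_p+\log 3\leq C_m\lambda^p\log(2r)$ with $C_m$ depending only on $m$. This proves the upper bound.

For the last assertion, fix $k\geq1$ and put $v=s_k-1$. The weights $1,v/s_0,\dots,v/s_{k-1}$ divide $v$ and have sum $v$. Let $X$ be the weighted projective space in which each of them is repeated $m+1$ times. Then $X$ is Gorenstein, with
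\[
\dim X=(m+1)(k+1)-1,\qquad \qQ(X)=(m+1)v\geq2^{2^{k-1}}.
\]
Suppose $e^{2\pi i\theta}$, with $0<\theta<1$, lies in the stabilizer of a point. Then $\theta v\in\mathbb Z$, so $\theta+\sum_{j<k}\{\theta v/s_j\}$ is a positive integer. The age of this element is $m+1$ times that integer. Hence every divisor with center in $\Sing(X)$ has log discrepancy at least $m+1$. Letting $k\to\infty$ shows that the base cannot be smaller than $2^{1/(m+1)}$.
\end{proof}

\end{document}
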